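\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Cdb}{\mathbb C}
\newcommand{\Rdb}{\mathbb R}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\fSp}{\widehat{\operatorname{Sp}}}

\begin{document}
\title[Open projections and spectral preservers]{Open projections and spectral preservers of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use support projections of r-ideals to solve Kaplansky's problem for $C^*$-algebras: a unital invertibility preserving linear map from a Banach algebra onto a semisimple Banach algebra is a Jordan homomorphism, provided that one of the two algebras is a $C^*$-algebra. We also prove the conjecture of Mathieu and Schick that unital surjective spectral isometries between $C^*$-algebras are Jordan isomorphisms. The proof rests on a structure theorem for spectrally bounded maps onto $C^*$-algebras.
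\end{abstract}
\maketitle

\section{INTRODUCTION}

A linear map $T$ between unital complex Banach algebras {\em preserves invertibility} if $Tx$ is invertible whenever $x$ is. It is a {\em spectral isometry} if $x$ and $Tx$ always have the same spectral radius, and a {\em Jordan homomorphism} if $T(x^2) = (Tx)^2$ for all $x$. Unital Jordan homomorphisms have the first property, and bijective ones have the second too. This paper is about the converses. {\em Kaplansky's problem} \cite{Kap}, in its now standard form (see \cite{Aup00}), asks whether every unital invertibility preserving linear map onto a semisimple Banach algebra is a Jordan homomorphism. The $C^*$-algebra case was taken up by Harris and Kadison \cite{HK}. The {\em Mathieu--Schick conjecture} \cite{MS1} asserts that every unital surjective spectral isometry between $C^*$-algebras is a Jordan isomorphism. It is a nonselfadjoint analogue of Kadison's theorem on isometries \cite{Kad}.

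For commutative range, Kaplansky's problem is answered by the Gleason--Kahane--\.Zelazko theorem. Positive answers are also known for maps onto $M_n$ \cite{Aup79}, for bijections between algebras of all operators on Banach spaces \cite{Sou}, for positive maps between $C^*$-algebras \cite{CHNRR}, and for maps onto a $C^*$-algebra with a faithful tracial state \cite{MSz}. The work closest to ours is that of Aupetit \cite{Aup00}. He showed by a perturbation argument that spectrum preserving surjections take idempotents to idempotents, and his method covers domains which are $C^*$-algebras of real rank zero. The Mathieu--Schick conjecture is known for $B(H)$ \cite{BS96}, for properly infinite von Neumann algebras \cite{MS2}, for algebras of real rank zero without tracial states \cite{LM} and certain nonsimple algebras built from these \cite{MSo}, and when there is a separating family of finite dimensional irreducible representations \cite{CR}. To our knowledge both questions have remained open for general $C^*$-algebras, the second even for ${\rm II}_1$ factors (see \cite{Mat}).

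One obstacle is that a $C^*$-algebra may have no nontrivial projections. We get around it with the idea on which Almus, Blecher and Sharma base their structure theory of operator algebras \cite{ABS}. In place of projections they use {\em r-ideals}, that is, closed right ideals with a contractive left approximate identity. Such an approximate identity converges weak* to the {\em support projection} of the ideal, which lies in the bidual. For $C^*$-algebras these are the {\em open projections} of Akemann \cite{Ake}. Our starting point is that an r-ideal has only one support projection, but many bounded approximate identities, and their spectra can be made to run along any path from $0$ to $1$. Each path gives a resolvent estimate for the image of the support projection, and together the estimates force this image to be an idempotent.

This is carried out in Section 2, which already solves Kaplansky's problem when both algebras are $C^*$-algebras. In Section 3 we apply the result to holomorphic families of maps, and obtain derivations. These are used in Section 4 to solve Kaplansky's problem when either the domain or the range is a $C^*$-algebra (Theorem \ref{kap}). In Section 5 we show that a spectrally bounded map onto an irreducible $C^*$-algebra either kills all commutators, or is a multiple of a Jordan homomorphism plus a trace. The final section proves the Mathieu--Schick conjecture, again with only one of the algebras assumed to be a $C^*$-algebra (Theorem \ref{ms}). We do not settle either question for two arbitrary semisimple Banach algebras.

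We now fix notation. The letters $A$ and $B$ denote nonzero unital complex Banach algebras. We write $G(A)$ for the invertible group and $G_0(A)$ for the component of $1$ in it, which consists of the finite products of exponentials. The spectrum and spectral radius of $x$ are $\Sp(x)$ and $r(x)$. The {\em full spectrum} $\fSp(x)$ is the complement of the unbounded component of $\Cdb \setminus \Sp(x)$. A linear map $T$ is {\em spectrally bounded} if $r(Tx) \leq M r(x)$ for some constant $M$ and all $x$. We put $[x,y] = xy-yx$ and $x \circ y = \frac12 (xy+yx)$. An {\em irreducible $C^*$-algebra} is a unital $C^*$-subalgebra of some $B(H)$ which acts irreducibly. Such an algebra is prime, has trivial center, and is weak* dense in $B(H)$.

The following standard facts will be used throughout.
\begin{itemize}
\item [(F1)] If $F$ is a holomorphic function from a domain in $\Cdb$ into a Banach algebra, then $r(F(z))$ is subharmonic. If $F$ is entire and $r(F(z))$ is bounded, then $\fSp(F(z))$ does not depend on $z$. These are Vesentini's theorem and the spectral Liouville theorem \cite[Theorems 3.4.7 and 3.4.14]{Aup}.
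\item [(F2)] If $B$ is semisimple, $q \in B$, and $r(y+q) = r(y)$ for all $y \in B$, then $q = 0$. This is due to Zem\'anek \cite[Theorem 5.3.1]{Aup}.
\item [(F3)] A spectrally bounded linear map from a Banach algebra onto a semisimple Banach algebra is bounded \cite[Theorem 5.5.2]{Aup}.
\item [(F4)] If $\theta$ is a unital Jordan homomorphism then $\Sp(\theta x) \subset \Sp(x)$. Indeed $\theta$ preserves products of the form $xyx$, so that $\theta(x) \theta(x^{-2}) \theta(x) = 1$ for invertible $x$.
\end{itemize}

\section{$r$-IDEALS AND THE FULL SPECTRUM}

In this section $A$ and $B$ are $C^*$-algebras, and $B \subset B(H)$ unitally. If $\Phi : A \to B(H)$ is bounded and linear, then $\tilde{\Phi} : A^{**} \to B(H)$ denotes its weak* continuous extension. Borel functions of selfadjoint elements are computed in $A^{**}$. If $x \in A$ is positive then $\overline{xA}$ is an r-ideal, and its support projection is $\chi_{(0,\infty)}(x)$.

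Lower bounds for operators are lost under weak limits, so we need strong convergence. This turns out to be automatic.

\begin{lemma} \label{dp} Let $\Phi : A \to B(H)$ be bounded and linear, and let $x \in A$ be selfadjoint. If a bounded sequence $(f_n)$ in $C(\Sp(x))$ converges pointwise to $f$, then $\Phi(f_n(x)) \to \tilde{\Phi}(f(x))$ strongly.
\end{lemma}

\begin{proof} By dominated convergence, $(f_n)$ is weakly Cauchy and $f_n(x) \to f(x)$ weak*. Fix $\xi \in H$. The map $g \mapsto \Phi(g(x)) \xi$ from $C(\Sp(x))$ to $H$ is weakly compact, since $H$ is reflexive. A weakly compact operator on a $C(K)$-space takes weakly Cauchy sequences to norm convergent ones \cite[Theorem VI.7.4]{DS}. So $\Phi(f_n(x)) \xi$ converges in norm, necessarily to its weak limit $\tilde{\Phi}(f(x)) \xi$.
\end{proof}

Suppose now that $\Phi : A \to B$ is a linear surjection with
\begin{equation} \label{comp}
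\Sp(\Phi x) \subset \fSp(x) , \qquad x \in A .
\end{equation}
Then $\Phi$ is bounded by (F3). By the open mapping theorem there is a constant $C$ such that every $y \in B$ equals $\Phi w$ for some $w$ with $\Vert w \Vert \leq C \Vert y \Vert$. We keep this notation in the next two results. The use of surjectivity in the first of them follows \cite{Aup00}.

\begin{lemma} \label{low} Let $e \in A$ be normal, and let $R$ be a half-line in $\Cdb$ with endpoint $\lambda$, whose distance from $\Sp(e)$ is at least $d > 0$. Then
$$\Vert (\lambda - \Phi e) \xi \Vert \geq \frac{d}{C} \, \Vert \xi \Vert , \qquad \xi \in H .$$
\end{lemma}

\begin{proof} Put $b = \lambda - \Phi e$. Let $y \in B$ with $\Vert y \Vert < d/C$, and write $y = \Phi w$ with $\Vert w \Vert < d$. Since $\Vert (\zeta - e)^{-1} \Vert \leq 1/d$ for $\zeta \in R$, the spectrum of $e+w$ misses $R$. Hence $\lambda \notin \fSp(e+w)$, and $b-y$ is invertible by (\ref{comp}).

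In particular $b$ is invertible, so $b = u|b|$ for a unitary $u \in B$. Let $s = \min \Sp(|b|)$. Then $b - su = u(|b|-s)$ is not invertible, and so $s \geq d/C$. Finally, $\Vert b \xi \Vert \geq s \Vert \xi \Vert$.
\end{proof}

\begin{proposition} \label{open} If $x \in A$ is positive and $p$ is the support projection of the r-ideal $\overline{xA}$, then $\tilde{\Phi}(p)$ is an idempotent.
\end{proposition}

\begin{proof} Put $P = \tilde{\Phi}(p)$. Fix $\lambda \in \Cdb \setminus \{ 0,1 \}$ and let $d(\lambda) = \min \{ |\lambda|, |\lambda - 1| \}$. Let $R$ be the vertical half-line from $\lambda$ which points upwards if ${\rm Im}\, \lambda \geq 0$, and downwards otherwise. The point of $R$ nearest to any real number is $\lambda$. Hence $0$ and $1$ belong to
$$W = \{ \zeta \in \Cdb : {\rm dist}(\zeta, R) \geq d(\lambda) \} .$$
This set is the complement of an open half-strip with a rounded end, so it is path connected. Choose a path $\gamma : [0,1] \to W$ with $\gamma(0) = 0$ and $\gamma(1) = 1$, and put
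$$f_n(t) = \gamma(\min \{ nt, 1 \}) , \qquad e_n = f_n(x) .$$
Then $(e_n)$ is a bounded left approximate identity for $\overline{xA}$, consisting of normal elements with spectrum in $W$. Also $f_n \to \chi_{(0,\infty)}$ pointwise on $[0,\infty)$. By Lemma \ref{dp} we have $\Phi e_n \to P$ strongly, and so Lemma \ref{low} gives
\begin{equation} \label{res}
\Vert (\lambda - P) \xi \Vert \geq \frac{d(\lambda)}{C} \, \Vert \xi \Vert , \qquad \xi \in H .
\end{equation}

The approximate identity depended on $\lambda$, but $P$ and $C$ do not. Thus (\ref{res}) holds for all $\lambda \neq 0,1$. Boundary points of $\Sp(P)$ are approximate eigenvalues, so they lie in $\{ 0,1 \}$, and hence $\Sp(P) \subset \{ 0,1 \}$. Now (\ref{res}) says that $\Vert (\lambda - P)^{-1} \Vert \leq C/d(\lambda)$. So the singularities of $\lambda (\lambda - 1) (\lambda - P)^{-1}$ are removable, and
$$P^2 - P = \frac{1}{2 \pi i} \int_{|\lambda| = 2} \lambda (\lambda - 1) (\lambda - P)^{-1} \, d \lambda = 0 ,$$
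as required.
\end{proof}

\begin{theorem} \label{core} For a linear surjection $\Phi : A \to B$ between unital $C^*$-algebras, the following are equivalent:
\begin{itemize}
\item [(i)] $\Phi$ is a unital Jordan homomorphism.
\item [(ii)] $\Sp(\Phi x) \subset \Sp(x)$ for all $x \in A$.
\item [(iii)] $\Sp(\Phi x) \subset \fSp(x)$ for all $x \in A$.
\end{itemize}
\end{theorem}

\begin{proof} By (F4), only (iii) $\Rightarrow$ (i) needs proof. By Proposition \ref{open}, $\Phi(1)$ is an idempotent. Its spectrum is $\{ 1 \}$, so $\Phi(1) = 1$.

Let $h \in A$ be selfadjoint, and put $E(U) = \tilde{\Phi}(\chi_U(h))$ for open $U \subset \Rdb$. Choose a continuous function $g \geq 0$ which is nonzero exactly on $U$. Then $\chi_U(h)$ is the support projection of $\overline{g(h) A}$, so that $E(U)$ is an idempotent. If $U$ and $V$ are disjoint then $E(U) + E(V) = E(U \cup V)$ is an idempotent too, which forces $E(U) E(V) = E(V) E(U) = 0$.

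Write $P_t = E((t,\infty))$. If $s < s' \leq t$ then $E((-\infty,s'))$ annihilates $P_t$ on both sides. As $s'$ decreases to $s$, these operators converge weak* to $1 - P_s$. Hence $P_s P_t = P_t P_s = P_t$ for $s \leq t$. That is, $\tilde{\Phi}$ is multiplicative on the algebra spanned by the projections $\chi_{(t,\infty)}(h)$, $t \in \Rdb$. The norm closure of this algebra contains $h$, and so $\Phi(h^2) = (\Phi h)^2$. By polarization, $\Phi(h \circ k) = \Phi h \circ \Phi k$ for selfadjoint $h$ and $k$, and then for all $h, k \in A$ by linearity.
\end{proof}

{\sc Remark.} Surjectivity is needed for (iii) $\Rightarrow$ (i). The map taking a continuous function on the circle to its Toeplitz operator satisfies (iii). However it sends the open projection given by a half-circle to an operator with spectrum $[0,1]$.

\section{HOLOMORPHIC FAMILIES AND DERIVATIONS}

If the domain of a map is a general Banach algebra, then it need not have any useful r-ideals. We shall therefore apply Theorem \ref{core} not to the given map, but to certain maps from its range to itself. These come from entire functions built out of exponentials, a device which in this subject goes back at least to \cite{Aup79}.

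\begin{proposition} \label{fam} Let $B$ be semisimple, and let $T_z : A \to B$, for $z \in \Cdb$, be linear surjections. Suppose that for each $x \in A$ the function $z \mapsto T_z x$ is entire and $\sup_z r(T_z x) < \infty$.
\begin{itemize}
\item [{\rm (1)}] Neither $\fSp(T_z x)$ nor $\ker T_z$ depends on $z$.
\item [{\rm (2)}] If $B$ is an irreducible $C^*$-algebra, then there is a derivation $D$ of $B$ such that $\frac{d}{dz} T_z x \big|_{z=0} = D(T_0 x)$ for all $x \in A$.
\end{itemize}
\end{proposition}

\begin{proof} (1) \ The first assertion is (F1). If $T_w k = 0$, it gives
$$r(T_z x + T_z k) = r(T_w(x+k)) = r(T_w x) = r(T_z x) , \qquad x \in A .$$
Since $T_z$ is surjective, $T_z k = 0$ by (F2).

(2) \ By (1), the formula $\Phi_z(T_0 x) = T_z x$ defines a linear bijection of $B$ which preserves full spectra. By Theorem \ref{core}, $\Phi_z(b^2) = \Phi_z(b)^2$ for $b \in B$. Also $\Phi_z(b)$ is entire in $z$, and $\Phi_0(b) = b$. Let $D(b)$ be its derivative at $0$. Then $D$ is linear and $D(b^2) = D(b) b + b D(b)$. On a prime ring of characteristic other than $2$, every additive map satisfying this identity is a derivation \cite{Her}.
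\end{proof}

A {\em biderivation} of $B$ is a bilinear map $B \times B \to B$ which is a derivation in each variable. The next lemma is a special case of a result of Bre\v{s}ar, Martindale and Miers \cite{BMM}. We include the short proof.

\begin{lemma} \label{bider} If $\Delta$ is a biderivation of an irreducible $C^*$-algebra $B \subset B(H)$, then there is a scalar $\kappa$ with $\Delta(b,c) = \kappa [b,c]$ for all $b,c \in B$.
\end{lemma}

\begin{proof} If $B = \Cdb$ then $\Delta = 0$. Otherwise $B$ is not commutative. Expanding $\Delta(by,cw)$ in the two possible orders gives $\Delta(b,c) [y,w] = [b,c] \Delta(y,w)$. Replacing $w$ by $vw$ we obtain
$$\Delta(b,c) \, v \, [y,w] = [b,c] \, v \, \Delta(y,w)$$
for all $v \in B$, and hence for all $v \in B(H)$. Choose $y,w \in B$ and $\xi, \eta \in H$ with $\langle [y,w] \xi , \eta \rangle = 1$. For $\zeta \in H$, take $v = \langle \, \cdot \, , \eta \rangle \zeta$ and apply both sides to $\xi$. This yields $\Delta(b,c) \zeta = \kappa [b,c] \zeta$, where $\kappa = \langle \Delta(y,w) \xi , \eta \rangle$.
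\end{proof}

\section{KAPLANSKY'S PROBLEM}

In the next three results $B$ is semisimple, and $T : A \to B$ is a unital linear surjection with
\begin{equation} \label{g0}
T(G_0(A)) \subset G(B) .
\end{equation}
This is formally weaker than preserving invertibility, and it has the advantage of passing to quotients of $A$.

\begin{lemma} \label{ker} The map $T$ is bounded, its kernel is a closed two-sided ideal, and
$$r(T(u)^{-1} T(ux)) = r(Tx) , \qquad u \in G_0(A), \; x \in A .$$
\end{lemma}

\begin{proof} If $u \in G_0(A)$ and $|\lambda| > r(x)$ then $u(\lambda - x) \in G_0(A)$, so that $\lambda - T(u)^{-1} T(ux)$ is invertible. Thus
\begin{equation} \label{sb}
r(T(u)^{-1} T(ux)) \leq r(x) .
\end{equation}
Taking $u = 1$, we see from (F3) that $T$ is bounded.

Write $u = e^{a_1} \cdots e^{a_n}$, and put $u_z = e^{z a_1} \cdots e^{z a_n}$. By (\ref{sb}), the surjections $T_z x = T(u_z)^{-1} T(u_z x)$ satisfy the hypotheses of Proposition \ref{fam}, and $T_0 = T$. Part (1) of that result gives the stated formula. It also shows that if $Tk = 0$ then $T(e^{za} k) = 0$ for all $a$ and $z$. Differentiating, $T(ak) = 0$. Passing to the opposite algebras gives $T(ka) = 0$.
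\end{proof}

\begin{proposition} \label{range} If $B$ is a $C^*$-algebra then $T$ is a Jordan homomorphism.
\end{proposition}

\begin{proof} Irreducible representations separate the points of $B$, and composing $T$ with one of them preserves (\ref{g0}). So we may assume that $B$ is irreducible. Since $\ker T$ is an ideal, the formula
$$\Delta(Tx,Ty) = T(xy) - T(x) T(y)$$
defines a bilinear map on $B$. Fix $a \in A$. The derivative of $T(e^{za})^{-1} T(e^{za} x)$ at $z = 0$ is $\Delta(Ta,Tx)$. By Proposition \ref{fam} (2), $\Delta$ is a derivation in its second variable. The family $T(x e^{za}) T(e^{za})^{-1}$ shows in the same way that it is a derivation in its first variable. By Lemma \ref{bider}, $\Delta(b,b) = 0$ for all $b \in B$. That is, $T(x^2) = (Tx)^2$.
\end{proof}

When it is the domain which is a $C^*$-algebra, we reverse the direction of the map.

\begin{proposition} \label{dom} If $A$ is a $C^*$-algebra and $T$ is injective, then $T(G_0(A)) = G_0(B)$.
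\end{proposition}

\begin{proof} Since $T$ is a homeomorphism, $T(G_0(A))$ is a connected open subset of $G(B)$ containing $1$. We must show that it is closed in $G(B)$. So suppose that $y_n \in G_0(A)$, that $y_n \to y$, and that $Ty$ is invertible. It is enough to prove that $y$ is invertible, for then $y \in G_0(A)$.

Suppose not. Write $y_n = u_n |y_n|$, where $u_n$ is a unitary in $G_0(A)$, and let $s_n = \min \Sp(|y_n|)$. Then $0 < s_n = \Vert y_n^{-1} \Vert^{-1} \leq \Vert y_n - y \Vert \to 0$. Hence $u_n (|y_n| - 2 s_n)_+ \to y$. Fix $n$ so large that the image of this element under $T$ is invertible, and put
$$u = u_n , \qquad f = (|y_n| - 2 s_n)_+ , \qquad k = (2 s_n - |y_n|)_+ .$$
Then $T(uf)$ is invertible, $fk = 0$, and $k \neq 0$.

For $x \in A$, the function
$$\varphi(\lambda) = r \big( T(u(f+\lambda))^{-1} \, T(u(f+\lambda)x) \big)$$
is defined and subharmonic near $0$, by (F1). If $\lambda$ is not real then $u(f+\lambda) \in G_0(A)$, so that $\varphi(\lambda) = r(Tx)$ by Lemma \ref{ker}. The submean inequality gives $\varphi(0) \leq r(Tx)$, and upper semicontinuity gives the reverse. Thus
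$$r(Tx) = r(T(uf)^{-1} T(ufx)) , \qquad x \in A .$$
The right side does not change if $x$ is replaced by $x+k$. By (F2) we have $Tk = 0$, contradicting injectivity.
\end{proof}

\begin{theorem} \label{kap} Let $T$ be a unital linear map from a unital Banach algebra $A$ onto a semisimple unital Banach algebra $B$. Suppose that $A$ or $B$ is a $C^*$-algebra. The following are equivalent:
\begin{itemize}
\item [(i)] $T$ is a Jordan homomorphism.
\item [(ii)] $T$ preserves invertibility.
\item [(iii)] $Tu$ is invertible for every $u \in G_0(A)$.
\end{itemize}
\end{theorem}

\begin{proof} (i) $\Rightarrow$ (ii) is (F4), and (ii) $\Rightarrow$ (iii) is trivial.

(iii) $\Rightarrow$ (i) \ If $B$ is a $C^*$-algebra, this is Proposition \ref{range}. Suppose that $A$ is a $C^*$-algebra. By Lemma \ref{ker}, so is $A/\ker T$. The induced map on this quotient satisfies (iii), since products of exponentials lift. So we may assume that $T$ is bijective. By Proposition \ref{dom}, $T^{-1}$ takes $G_0(B)$ into $G(A)$. Its range is a $C^*$-algebra, so it is a Jordan homomorphism by Proposition \ref{range}. Hence so is $T$.
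\end{proof}

{\sc Remarks.} 1) \ If $T$ is not assumed to be unital, one may apply the theorem to $T(1)^{-1} T$. Thus for $A$ and $B$ as in the theorem, the linear surjections which preserve invertibility are exactly the maps $x \mapsto b \, \theta(x)$, with $b \in G(B)$ and $\theta$ a surjective Jordan homomorphism.

\smallskip

2) \ Proposition \ref{range} also holds if $B = B(X)$ for a Banach space $X$. Indeed a linear bijection of $B(X)$ which preserves full spectra is an automorphism or antiautomorphism, by \cite{BS96}. This can replace Theorem \ref{core} in the proof of Proposition \ref{fam} (2), and the proof of Lemma \ref{bider} needs only rank one operators.

\section{SPECTRALLY BOUNDED MAPS}

For a spectrally bounded map we have no control over $T(e^{za})^{-1}$, and so we use the family $T(e^{za} x e^{-za})$ instead. This leads to a Lie homomorphism, that is, a linear map preserving $[ \cdot , \cdot ]$. The next lemma belongs to the theory of Lie maps developed by Bre\v{s}ar \cite{Bre}, and its proof follows his method. We give the details because our maps need not be injective.

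We use the theorem on commuting traces (\cite[Theorem 1]{Bre}, completed in \cite{BS03} to cover rings such as $M_2$). It states the following. Let $R$ be a prime ring of characteristic other than $2$, let $Q : R \times R \to R$ be biadditive, and suppose that $q(b) = Q(b,b)$ commutes with $b$ for every $b \in R$. Then $q(b) = \lambda b^2 + m_0(b) b + \nu_0(b)$, where $\lambda$, $m_0(b)$ and $\nu_0(b)$ lie in the extended centroid of $R$, and $m_0$ is additive.

For an irreducible $C^*$-algebra $B$ the extended centroid is $\Cdb$. Indeed its elements are given by bimodule maps $\phi$ from nonzero ideals into $B$. These satisfy $\phi(b) v c = b v \phi(c)$ for $v \in B$, and so are scalar by the last step in the proof of Lemma \ref{bider}. If moreover $B \neq \Cdb$ and $Q$ is bilinear, then $m_0$ is linear. For $q(tb) = t^2 q(b)$ gives $m_0(tb) = t m_0(b)$ when $b$ is not a scalar, and every scalar is a difference of two such elements.

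\begin{lemma} \label{lie} Let $L$ be a Lie homomorphism from $A$ onto an irreducible $C^*$-algebra $B \subset B(H)$, where $\dim H \geq 2$. Then there are $\lambda \in \{ 1,-1 \}$ and a linear functional $m$ on $A$, such that $\theta = \lambda L + m(\cdot) 1$ is a unital Jordan homomorphism onto $B$.
\end{lemma}

\begin{proof} We write $\equiv$ for equality modulo $\Cdb 1$. Let $s : B \to A$ be a linear right inverse of $L$. If $b \in B$, $k \in \ker L$ and $t \in \Cdb$, then $L((s(b) + tk)^2)$ commutes with $L(s(b)+tk) = b$. Comparing powers of $t$, we see that each of
$$q(b) = L(s(b)^2) , \qquad g_k(b) = L(k \circ s(b)) , \qquad L(k^2)$$
commutes with $b$. Since $b$ is arbitrary, $L(k^2) \equiv 0$. Polarizing $[g_k(b),b] = 0$ gives $[g_k(b),c] = [b,g_k(c)]$, and so this expression is a biderivation. By Lemma \ref{bider}, $g_k(b) \equiv \kappa(k) b$ for all $b$, for a unique scalar $\kappa(k)$. By uniqueness, $\kappa$ is linear. Applying the theorem on commuting traces to $q$, we conclude that there are a scalar $\lambda$ and a linear functional $m$ on $A$ with
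$$L(x^2) \equiv \lambda (Lx)^2 + 2 m(x) Lx , \qquad x \in A .$$
If $\dim H = 2$ then $b^2 \equiv {\rm Tr}(b) b$, so that after changing $m$ we may assume in this case that $\lambda = 1$.

For $x,y \in A$ write $b = Lx$ and $c = Ly$. By polarization,
\begin{equation} \label{pol}
L(x \circ y) = \lambda \, b \circ c + m(x) c + m(y) b + \nu(x,y) 1
\end{equation}
for scalars $\nu(x,y)$. It follows that $\theta = \lambda L + m(\cdot) 1$ satisfies $\theta(x \circ y) - \theta x \circ \theta y = \varepsilon(x,y) 1$, where
$$\varepsilon(x,y) = \lambda \nu(x,y) + m(x \circ y) - m(x) m(y) .$$
Using (\ref{pol}) twice in each case, we find that
\begin{align*}
L(x^2 \circ y) & \equiv \lambda^2 \, b^2 \circ c + 2 \lambda m(x) \, b \circ c + \lambda m(y) b^2 \\
& \qquad + \big( \lambda \nu(x,x) + m(x^2) \big) c + 2 m(x) m(y) b , \\
L(x \circ (x \circ y)) & \equiv \lambda^2 \, b \circ (b \circ c) + 2 \lambda m(x) \, b \circ c + \lambda m(y) b^2 \\
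& \qquad + m(x)^2 c + \big( \lambda \nu(x,y) + m(x) m(y) + m(x \circ y) \big) b .
\end{align*}
In any algebra, $x^2 \circ y - x \circ (x \circ y) = \frac14 [x,[x,y]]$. Subtracting, we therefore obtain
\begin{equation} \label{ass}
\frac{1 - \lambda^2}{4} \, [b,[b,c]] \equiv \varepsilon(x,x) c - \varepsilon(x,y) b .
\end{equation}

If $\dim H \geq 3$, then by Kadison's transitivity theorem there are $b,c \in B$ which leave a three dimensional subspace invariant, and act on it as ${\rm diag}(0,1,2)$ and $E_{12} + E_{13}$. On this subspace $[b,[b,c]]$ acts as $E_{12} + 4 E_{13}$, so it is not in the span of $1$, $b$ and $c$. Thus $\lambda^2 = 1$ in all cases. Given $x$, we now choose $y$ with $c \notin {\rm Span} \{ 1,b \}$, and (\ref{ass}) gives $\varepsilon(x,x) = 0$. So $\theta$ is a Jordan homomorphism.

Since $L(1)$ is central, $\theta(1)$ is a scalar idempotent. It is not $0$, or else $\theta = 0$ and $L$ would be scalar valued. So $\theta$ is unital. It is surjective because $Lx = \lambda \theta(x - m(x) 1)$.
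\end{proof}

\begin{theorem} \label{sbd} Let $T$ be a spectrally bounded linear map from a unital Banach algebra $A$ onto an irreducible $C^*$-algebra $B \subset B(H)$. Then there is a scalar $\mu$, which we take to be $0$ if $\dim H = 1$, such that
$$T[x,y] = \mu [Tx,Ty] , \qquad x,y \in A .$$
If $\mu \neq 0$ then $T = \alpha \theta + \tau(\cdot) 1$. Here $\alpha = \pm \mu^{-1}$, the map $\theta$ is a unital Jordan homomorphism onto $B$, and $\tau$ is a spectrally bounded linear functional which vanishes on commutators.
\end{theorem}

\begin{proof} By (F3), $T$ is bounded. Fix $a \in A$ and put $T_z x = T(e^{za} x e^{-za})$. Similar elements have the same spectral radius, so Proposition \ref{fam} applies. It gives a derivation $D_a$ of $B$ with $T[a,x] = D_a(Tx)$ for all $x$. Since also $T[a,x] = - D_x(Ta)$, the formula $\Delta(Ta,Tx) = T[a,x]$ defines a biderivation of $B$. The first assertion now follows from Lemma \ref{bider}.

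If $\mu \neq 0$ then $\mu T$ is a Lie homomorphism, and Lemma \ref{lie} gives the formula for $T$, with $\tau$ a linear functional. Since $Tx$ and $\theta x$ commute, $|\tau(x)| \leq r(Tx) + |\alpha| r(\theta x)$. So $\tau$ is spectrally bounded by (F4), and in particular bounded. The entire function $\tau(e^{za} x e^{-za})$ is then bounded, hence constant, and so $\tau([a,x]) = 0$.
\end{proof}

{\sc Remark.} The case $\mu = 0$ does occur with $\dim H \geq 2$. For example, every linear bijection from the commutative $C^*$-algebra $\Cdb^4$ onto $M_2$ is spectrally bounded.

\medskip

For maps onto $C^*$-algebras, the first part of the next result removes the real rank hypothesis from \cite{LM}. The second part applies to maps between ${\rm II}_1$ factors, or between UHF algebras.

\begin{corollary} Let $T : A \to B$ be a unital spectrally bounded linear surjection between $C^*$-algebras.
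\begin{itemize}
\item [{\rm (1)}] If $A$ has no tracial state, then $T$ is a Jordan homomorphism.
\item [{\rm (2)}] If $A$ has a unique tracial state ${\rm tr}$, and $B \neq \Cdb$ is primitive, then $T = \alpha \theta + (1 - \alpha) {\rm tr}(\cdot) 1$ for a scalar $\alpha \neq 0$ and a surjective Jordan homomorphism $\theta$.
\end{itemize}
\end{corollary}

\begin{proof} A bounded functional on $A$ which vanishes on commutators is a linear combination of tracial states, by the uniqueness of the Jordan decomposition. So the closed span of the commutators has codimension $0$ in case (1), and codimension $1$ in case (2). Let $\pi$ be an irreducible representation of $B$, which is arbitrary in case (1) and faithful in case (2). Then $\pi T$ cannot vanish on all commutators, so $\pi T = \alpha \theta + \tau(\cdot) 1$ as in Theorem \ref{sbd}. In case (1) we have $\tau = 0$, and in case (2) $\tau$ is a multiple of ${\rm tr}$. Evaluating at $1$ gives $\alpha + \tau(1) = 1$, and both assertions follow.
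\end{proof}

\section{SPECTRAL ISOMETRIES}

In the next three lemmas $A$ is semisimple, $B$ is a $C^*$-algebra, and $T : A \to B$ is a unital bijective spectral isometry. Put $S = T^{-1}$. Both maps are bounded, by (F3). We have $r(Sb - \lambda) = r(b - \lambda)$ for all scalars $\lambda$, and a compact convex subset of $\Cdb$ is the intersection of the closed disks containing it. Hence
\begin{equation} \label{conv}
\Sp(Sb) \subset {\rm conv} \, \Sp(b) , \qquad b \in B .
\end{equation}
Write $\{ b,c \} = T[Sb,Sc]$. For each irreducible representation $\pi$ of $B$, Theorem \ref{sbd} applied to $\pi T$ gives a scalar $\mu_\pi$ with
\begin{equation} \label{mu}
\pi(\{ b,c \}) = \mu_\pi \, \pi([b,c]) , \qquad b,c \in B .
\end{equation}
We first bound $\mu_\pi$ from below. For this we use a left ideal of the form $\overline{A(1-a)}$, the kind studied for contractions $a$ in \cite[Section 3]{ABS}.

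\begin{lemma} \label{big} If $\pi_0$ is an irreducible representation of $B$ of dimension at least $2$, then $|\mu_{\pi_0}| \geq 1$.
\end{lemma}

\begin{proof} Suppose that $|\mu_{\pi_0}| < \delta < 1$. Choose $b,c \in B$ such that $v = [b,c]$ is not in $\ker \pi_0$. Put $w = \{ b,c \}$ and $e = (\delta^2 v^* v - w^* w)_+$, and let $J$ be the closed ideal generated by $e$. By (\ref{mu}),
$$\pi(e) = (\delta^2 - |\mu_\pi|^2)_+ \, \pi(v^* v)$$
for every irreducible $\pi$. Thus $\pi_0(J) \neq (0)$, and $|\mu_\pi| < \delta$ whenever $\pi(J) \neq (0)$. Since $\pi_0$ is irreducible on $J$, the $C^*$-algebra $J$ is not commutative. So it contains an element $x$ with $x^2 = 0$ and $\Vert x \Vert = 1$ (see \cite[2.12.21]{Dix}). The elements
$$h_z = e^z x + e^{-z} x^* , \qquad z \in \Cdb ,$$
all have square $x x^* + x^* x$, and hence have spectral radius $1$.

Put $a = S(h_0)$. Since $h_0 \in J$ is selfadjoint of norm $1$, (\ref{mu}) shows that the map $\{ h_0 , \cdot \}$ on $B$ has norm at most $2 \delta$. This map is similar, via $T$, to the map ${\rm ad}\, a = [a, \cdot]$ on $A$. Hence $r({\rm ad}\, a) \leq 2 \delta$.

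We have $r(a) = 1$, and $\Sp(a) \subset [-1,1]$ by (\ref{conv}). Replacing $x$ by $-x$ if necessary, we may assume that $1 \in \Sp(a)$. This is a boundary point of the spectrum, so $1-a$ is not left invertible, and $N = \overline{A(1-a)}$ is a proper left ideal. Let $\rho$ be the representation of $A$ on $A/N$ by left multiplication. Then $\rho(a)$ fixes $1+N$, so that $1 \in \Sp(\rho(a))$. The identity $[a,y] = (a-1) y + y (1-a)$ shows that ${\rm ad}\, a$ leaves $N$ invariant, and induces $\rho(a) - 1$ on $A/N$. Therefore $r(\rho(a) - 1) \leq 2 \delta$, and
$$\fSp(\rho(a)) \subset \{ \lambda \in \Cdb : |\lambda - 1| \leq 2 \delta \} .$$
On the other hand, $F(z) = \rho(S h_z)$ is entire with $r(F(z)) \leq 1$, and $F(0) = \rho(a)$ while $F(i \pi) = - \rho(a)$. By (F1), $-1 \in \fSp(\rho(a))$. So $2 \leq 2 \delta$, a contradiction.
\end{proof}

\begin{lemma} \label{nonc} If $\pi : B \to B(H)$ is irreducible and $\dim H \geq 2$, then $\pi T$ is a Jordan homomorphism.
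\end{lemma}

\begin{proof} By Lemma \ref{big} and Theorem \ref{sbd}, there is a unital Jordan homomorphism $\theta : A \to \pi(B)$ such that
$$\theta(Sb) = \beta \pi(b) + t(b) 1 , \qquad b \in B ,$$
where $t \in B^*$ and $|\beta| = |\mu_\pi| \geq 1$. If $b \geq 0$ then the right side is normal, and its spectrum lies in $[0,\infty)$ by (F4) and (\ref{conv}). So $\theta S$ is a unital positive map, and so is its weak* continuous extension $\Theta$ to $B^{**}$.

Write $B^{**} = B(H) \oplus {\mathcal N}$, in such a way that the normal extension of $\pi$ is the projection onto the first summand. If $p \in B(H)$ is a rank one projection, then $\Theta(p) = \beta p + t(p) 1$ lies between $0$ and $1$. So $t(p)$ and $t(p) + \beta$ both lie in $[0,1]$. Since $|\beta| \geq 1$, there are only two possibilities. Either $\beta = 1$ and $t(p) = 0$ for all such $p$, or $\beta = -1$ and $t(p) = 1$ for all such $p$. On ${\mathcal N}$ we have $\Theta = t(\cdot) 1$, so that $t$ is positive there. In both cases, then, $t$ is a positive normal functional on $B^{**}$, and $t(1) = 1 - \beta$.

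In the first case $t = 0$, and $\pi T = \theta$. In the second case $t(1) = 2$, which forces $\dim H = 2$ and $t = {\rm Tr} \circ \pi$. Then $\theta S = j \pi$, where $j(y) = {\rm Tr}(y) 1 - y$. The map $j$ is an antiautomorphism of $M_2$ of order two, and so $\pi T = j \theta$ is again a Jordan homomorphism.
\end{proof}

Let $I$ be the intersection of the kernels of the irreducible representations of $B$ of dimension at least $2$. If there are none, put $I = B$.

\begin{lemma} \label{char} If $\chi$ is a character of $B$ which does not vanish on $I$, then $\chi T$ is a character of $A$.
\end{lemma}

\begin{proof} If $b \in I$ and $c \in B$, then every irreducible representation annihilates $[b,c]$, and hence also $\{ b,c \}$ by (\ref{mu}). So $I$ is central in $B$, and $S(I)$ is central in $A$. Moreover $S(I)$ is the intersection of the kernels of the maps $\pi T$ in Lemma \ref{nonc}. It is therefore a closed ideal of $A$, by (F4) and Lemma \ref{ker}.

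Let ${\mathcal F} = \{ f \in I : 0 \leq f \leq 1 , \, \chi(f) = 1 \}$, a nonempty convex set. For $f \in {\mathcal F}$, let $E_f$ be the weak* compact set of characters $\psi$ of $A$ with $\psi(Sf) = 1$. We have $1 \in \Sp(Sf)$, since $r(Sf) = 1$ and $\Sp(Sf) \subset [0,1]$. So the commutative Banach algebra $S(I)$ has a character $\psi_0$ with $\psi_0(Sf) = 1$, and $x \mapsto \psi_0(x \, Sf)$ extends it to a character of $A$. Thus $E_f \neq \emptyset$.

For every character $\psi$ of $A$, the functional $\psi S$ is a state on $B$, by (\ref{conv}). Hence $E_f \cap E_g = E_{(f+g)/2}$ for $f,g \in {\mathcal F}$. By compactness, some $\psi$ lies in all the sets $E_f$. The state $\omega = \psi S$ is then $1$ on all of ${\mathcal F}$, so its restriction to the commutative $C^*$-algebra $I$ is the point mass at $\chi$. For $b \in B$ and $f \in {\mathcal F}$, the Cauchy--Schwarz inequality gives $\omega(b) = \omega(bf) = \chi(bf) = \chi(b)$. That is, $\chi T = \psi$.
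\end{proof}

\begin{theorem} \label{ms} Let $T : A \to B$ be a unital linear surjection between semisimple unital Banach algebras. Suppose that $A$ or $B$ is a $C^*$-algebra. The following are equivalent:
\begin{itemize}
\item [(i)] $T$ is a Jordan isomorphism.
\item [(ii)] $\Sp(Tx) = \Sp(x)$ for all $x \in A$.
\item [(iii)] $r(Tx) = r(x)$ for all $x \in A$.
\end{itemize}
\end{theorem}

\begin{proof} (i) $\Rightarrow$ (ii) follows from (F4) applied to $T$ and $T^{-1}$, and (ii) $\Rightarrow$ (iii) is trivial.

(iii) $\Rightarrow$ (i) \ If $Tk = 0$ then $r(x+k) = r(x)$ for all $x \in A$, so that $k = 0$ by (F2). Thus $T$ is bijective. Replacing it by its inverse if necessary, we may assume that $B$ is a $C^*$-algebra. Let $x \in A$ and $d = T(x^2) - (Tx)^2$. By Lemma \ref{nonc}, $d \in I$. If $d \neq 0$ then $\chi(d) \neq 0$ for some irreducible representation $\chi$. This must be a character, and it does not vanish on $I$. But then $\chi(d) = 0$ by Lemma \ref{char}. Hence $d = 0$.
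\end{proof}

\begin{thebibliography}{99}

\bibitem{Ake} C. A. Akemann, {\em The general Stone--Weierstrass problem,} J. Funct. Anal. {\bf 4} (1969), 277--294.

\bibitem{ABS} M. Almus, D. P. Blecher, and S. Sharma, {\em Ideals and structure of operator algebras,} J. Operator Theory {\bf 67} (2012), 397--436.

\bibitem{Aup79} B. Aupetit, {\em Une g\'en\'eralisation du th\'eor\`eme de Gleason--Kahane--\.Zelazko pour les alg\`ebres de Banach,} Pacific J. Math. {\bf 85} (1979), 11--17.

\bibitem{Aup} B. Aupetit, {\em A primer on spectral theory,} Springer-Verlag, New York, 1991.

\bibitem{Aup00} B. Aupetit, {\em Spectrum-preserving linear mappings between Banach algebras or Jordan--Banach algebras,} J. London Math. Soc. {\bf 62} (2000), 917--924.

\bibitem{Bre} M. Bre\v{s}ar, {\em Commuting traces of biadditive mappings, commutativity-preserving mappings and Lie mappings,} Trans. Amer. Math. Soc. {\bf 335} (1993), 525--546.

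\bibitem{BMM} M. Bre\v{s}ar, W. S. Martindale III, and C. R. Miers, {\em Centralizing maps in prime rings with involution,} J. Algebra {\bf 161} (1993), 342--357.

\bibitem{BS96} M. Bre\v{s}ar and P. \v{S}emrl, {\em Linear maps preserving the spectral radius,} J. Funct. Anal. {\bf 142} (1996), 360--368.

\bibitem{BS03} M. Bre\v{s}ar and P. \v{S}emrl, {\em Commuting traces of biadditive maps revisited,} Comm. Algebra {\bf 31} (2003), 381--388.

\bibitem{CHNRR} M.-D. Choi, D. Hadwin, E. Nordgren, H. Radjavi, and P. Rosenthal, {\em On positive linear maps preserving invertibility,} J. Funct. Anal. {\bf 59} (1984), 462--469.

\bibitem{CR} C. Costara and D. Repov\v{s}, {\em Spectral isometries onto algebras having a separating family of finite-dimensional irreducible representations,} J. Math. Anal. Appl. {\bf 365} (2010), 605--608.

\bibitem{Dix} J. Dixmier, {\em $C^*$-algebras,} North-Holland, Amsterdam, 1977.

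\bibitem{DS} N. Dunford and J. T. Schwartz, {\em Linear operators, Part I,} Interscience, New York, 1958.

\bibitem{HK} L. A. Harris and R. V. Kadison, {\em Affine mappings of invertible operators,} Proc. Amer. Math. Soc. {\bf 124} (1996), 2415--2422.

\bibitem{Her} I. N. Herstein, {\em Jordan derivations of prime rings,} Proc. Amer. Math. Soc. {\bf 8} (1957), 1104--1110.

\bibitem{Kad} R. V. Kadison, {\em Isometries of operator algebras,} Ann. of Math. {\bf 54} (1951), 325--338.

\bibitem{Kap} I. Kaplansky, {\em Algebraic and analytic aspects of operator algebras,} CBMS Regional Conf. Ser. in Math. 1, Amer. Math. Soc., Providence, 1970.

\bibitem{LM} Y.-F. Lin and M. Mathieu, {\em Jordan isomorphism of purely infinite $C^*$-algebras,} Quart. J. Math. {\bf 58} (2007), 249--253.

\bibitem{Mat} M. Mathieu, {\em A collection of problems on spectrally bounded operators,} Asian-Eur. J. Math. {\bf 2} (2009), 487--501.

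\bibitem{MS1} M. Mathieu and G. J. Schick, {\em First results on spectrally bounded operators,} Studia Math. {\bf 152} (2002), 187--199.

\bibitem{MS2} M. Mathieu and G. J. Schick, {\em Spectrally bounded operators from von Neumann algebras,} J. Operator Theory {\bf 49} (2003), 285--293.

\bibitem{MSz} M. Mathieu and F. Schulz, {\em Invertibility preserving mappings onto finite $C^*$-algebras,} Studia Math. (2023).

\bibitem{MSo} M. Mathieu and A. R. Sourour, {\em Spectral isometries on non-simple $C^*$-algebras,} Proc. Amer. Math. Soc. {\bf 142} (2014), 129--135.

\bibitem{Sou} A. R. Sourour, {\em Invertibility preserving linear maps on ${\mathcal L}(X)$,} Trans. Amer. Math. Soc. {\bf 348} (1996), 13--30.

\end{thebibliography}
\end{document}
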